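\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\hh}{\mathfrak h}
\newcommand{\LL}{\mathcal L}
\newcommand{\one}{\mathbf 1}
\newcommand{\ii}{\mathbf i}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Lozenge tilings with a free boundary and the Gaussian free field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider uniformly random lozenge tilings of a simply connected domain with one straight free side. The rest of the boundary is any piecewise smooth curve with any boundary heights, and frozen regions are allowed. We prove that in the liquid region the centered height function converges to the Gaussian free field in the Kenyon--Okounkov complex structure, with Neumann condition on the free side and Dirichlet condition elsewhere. Equivalently, the symmetric tilings of a symmetric domain fluctuate like $\sqrt2$ times the even part of the field that governs all its tilings. No assumption is made on the shape of the liquid region or on the microscopic form of the fixed boundary.
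\end{abstract}

\maketitle

\section{Introduction}

Take a large domain on the triangular grid whose right side is a vertical segment. Tile it by lozenges, allowing a horizontal lozenge to stick out halfway through this side at any position. Such a side is called \emph{free}. A tiling and its mirror image form a symmetric tiling of the doubled domain. When the domain is half of a hexagon, these tilings are the symmetric boxed plane partitions.

For fixed boundaries, the height function has a limit shape in every domain \cite{CKP}. Kenyon and Okounkov \cite{KO} put a complex structure on its liquid region and predicted that the fluctuations are the Dirichlet Gaussian free field (GFF) in this structure. This was proved for specially constructed boundaries without frozen regions \cite{Ke,BLR,La}, and for trapezoids and their gluings \cite{Pe,BG,BGG}. A general criterion is given in \cite{CLR}. Recently Huang \cite{Hu} proved the prediction for simply connected polygons whose sides cycle through the lattice directions, assuming that the liquid region is connected and that no interior height is forced.

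Less is known when a side is free. Di Francesco and Reshetikhin \cite{DR} computed the limit shape of the half-hexagon. Panova \cite{Pa} proved its existence, and showed that both the limit shape and the GUE-corners process at the opposite side agree with those of the full hexagon. Correlations near a free side were found in exactly solvable cases in \cite{CK,BBNV}, and Gaussian fluctuations of free-boundary rail-yard graphs in \cite{Li}. The closest result to ours is due to Berestycki, Lis and Qian \cite{BLQ}. They obtained the Neumann GFF for dimers on the half-plane of the square lattice, where the limit shape is flat.

Here we determine the global fluctuations for a general domain with a free side. Unlike the two statistics of \cite{Pa}, they distinguish the free boundary from the doubled domain.

\begin{theorem}[Theorem~\ref{t:main} and Corollary~\ref{c:double}]
Suppose that the rescaled doubled domains converge to a Jordan domain with piecewise smooth boundary, and that their boundary heights converge. Let $L$ be the liquid region of the limit shape, and let $\Phi$ be the Dirichlet GFF on $L$ in the Kenyon--Okounkov complex structure. Then the centered height function of the free boundary tiling converges on the left half of $L$ to
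\[
\frac{\Phi(x)+\Phi(\bar x)}{\sqrt2},
\]
where $\bar x$ is the mirror image of $x$. This is the GFF with Neumann condition on the free side and Dirichlet condition on the rest of the boundary.
\end{theorem}

The proof also applies when there is no free side, and then gives the Kenyon--Okounkov prediction in the same generality. We do not treat curved free boundaries, or free sides lying on different lines.

A general domain has no character formula like the one used in \cite{Pa}. We study instead how the mean height responds to a monotone perturbation of the measure. The covariance is one such response. We show that every bounded response is harmonic, by a rigidity property of rank-one changes of the inverse Kasteleyn matrix. Both boundary conditions then come from exact identities, without any asymptotics of correlation kernels near the boundary. Gaussianity follows by revealing the heights one at a time.

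The exact identities are built on the tower moves of Luby, Randall and Sinclair \cite{LRS}, and on Wilson's observation \cite{Wi} that column sums obey a heat equation under these moves; see also \cite{LT}. The link between towers and an inverse Kasteleyn entry appears in \cite{CF}. We also use Sheffield's cluster swapping \cite{Sh} and a switching inequality of the kind found in \cite{JSV}. The main external inputs are the variational principle \cite{CKP}, the regularity theorem of De Silva and Savin \cite{DS}, and Aggarwal's theorem on local statistics \cite{Ag}.

Section~\ref{s:prelim} fixes the notation and states these inputs. The identities are proved in Section~\ref{s:towers}. Sections~\ref{s:interior} and~\ref{s:boundary} treat the interior and the boundary, and the main results are in Section~\ref{s:gff}.

\section{Preliminaries}\label{s:prelim}

\subsection{Basic definitions}
The triangular lattice is generated by $e_1=(0,1)$, $e_2=(\frac{\sqrt3}2,-\frac12)$ and $e_3=-e_1-e_2$. Its edges are oriented from $x$ to $x+e_i$. We write $\partial_i$ for the derivative along $e_i$, and $\{i,j,k\}=\{1,2,3\}$. Area is normalized so that there is one vertex per unit area. The line $\mathbb Re_1$ is the \emph{axis}, $x\mapsto\bar x$ is the reflection in it, and $A^-$ is the part of a set $A$ strictly to its left.

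A \emph{height function} satisfies $h(\sum n_ie_i)\in\mathbb Z+\frac13\sum n_i$ and
\[
\omega_i(x):=\tfrac13-h(x+e_i)+h(x)\in\{0,1\}.
\]
An edge is \emph{slack} if $\omega=1$ and \emph{tight} if $\omega=0$. Each triangle has exactly one slack edge, and the slack edges are the short diagonals of the lozenges.

\smallskip
\noindent\textbf{Setting.} Let $\Omega$ be a Jordan domain with piecewise smooth boundary, symmetric about the axis. Let $\widehat R_N$ be symmetric, simply connected, tileable regions. We assume that the graphs of their boundary heights, scaled by $1/N$, converge in the Hausdorff metric to the graph of a continuous function on $\partial\Omega$. Let $R_N$ be the closed left half of $\widehat R_N$. A \emph{free boundary tiling} is a height function on $R_N$ with the prescribed values on $\partial\widehat R_N$. We also allow the case with no free side, where $\Omega$ consists of a Jordan domain at positive distance from the axis together with its mirror image.
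\smallskip

A \emph{system} $(D,\gamma)$ consists of a set $D$ of vertices of $R_N\setminus\partial\widehat R_N$ and a height function $\gamma$ on $R_N$. It carries the uniform measure on the height functions equal to $\gamma$ outside $D$. The vertices of $D$ are \emph{active} and all others are \emph{fixed}. These measures satisfy the FKG inequality and are stochastically increasing in $\gamma$. We extend $h$ by zero outside $R_N$ and put
\[
\langle h,f\rangle=\int f(x)\,h([Nx])\,dx,
\]
where $[\cdot]$ is the nearest vertex.

\subsection{The limit shape}
For a function $\hh$ put $\theta_i=\pi(\frac13-\partial_i\hh)$, so that $\sum\theta_i=\pi$. The \emph{limit shape} $\hh$ is the unique minimizer of $\int_\Omega\sum_i\int_0^{\theta_i}\log(2\sin t)\,dt\,dx$ with the given boundary values and with all $\theta_i\ge0$. It is symmetric. We extend it continuously to the plane.

\begin{proposition}[\cite{CKP}]\label{p:ckp}
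For each $\varepsilon>0$ there is $c>0$ such that, for large $N$, a uniform tiling of $\widehat R_N$ has $\max_x|h(x)-N\hh(x/N)|>\varepsilon N$ with probability at most $e^{-cN^2}$.
\end{proposition}

Call a sequence of height functions \emph{close} if this maximum is $o(N)$. Call a sequence of random height functions \emph{concentrated} if, for some $\delta_N\to0$, the maximum exceeds $\delta_NN$ with probability $O(e^{-N})$.

\begin{lemma}\label{l:conc}
The uniform free boundary tiling is concentrated. So is the height function of any sequence of systems $(D_N,\gamma_N)$ with $\gamma_N$ close.
\end{lemma}

\begin{proof}
Let $Z$ be the number of free boundary tilings. Fix the heights on the axis, and let $B$ count the tilings with these heights that deviate by more than $\varepsilon N$. Gluing two of them gives $B^2\le e^{-cN^2}Z^2$. There are $e^{O(N)}$ choices on the axis, so the deviation has probability at most $e^{-c'N^2}$.

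It follows that some $\gamma^0$ within $\varepsilon N$ of the limit shape gives a system $(D_N,\gamma^0)$ in which this probability is at most $2e^{-c'N^2}$. Compare $\gamma_N$ with $\gamma^0\pm\lceil2\varepsilon N\rceil$ by monotonicity, and let $\varepsilon\to0$ slowly.
\end{proof}

The \emph{liquid region} $L$ is the set of points of $\Omega$ where $\hh$ is differentiable and all $\theta_i>0$.

\begin{proposition}[{\cite[Theorem 4.1]{DS}}; see also {\cite[Section 2]{Ag}}]\label{p:ds}
The set $L$ is open and $\hh$ is smooth on it. For each $\eta>0$ there is $\delta>0$ with the following property. If $\min_i\theta_i(x)\ge\eta$ and $B(x,r)\subset\Omega$, then $B(x,\delta r)\subset L$ and $\min_i\theta_i\ge\eta/2$ there.
\end{proposition}

A straight path of tight edges will be called a \emph{run}. We will often use the following consequence of $\partial_i\hh<\frac13$.
\begin{itemize}
\item[$(\ast)$] Let $A\subset L$ be compact and $c>0$. A concentrated height function has a run of length $cN$ in $NA$ with probability $O(e^{-N})$.
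\end{itemize}

\subsection{The complex structure}
On $L$ define $\zeta=(z,w)$ by
\[
1+z+w=0,\qquad \im z>0,\qquad |z|=\frac{\sin\theta_1}{\sin\theta_3},\qquad |w|=\frac{\sin\theta_2}{\sin\theta_3}.
\]
Following \cite{KO}, a function $\phi$ on $L$ is \emph{holomorphic} if $w\,\partial_1\phi=z\,\partial_2\phi$. The Euler--Lagrange equation $\sum_i\partial_i\log\sin\theta_i=0$ says that $z$ is holomorphic. Hence so is
\[
Q_p(x)=az(x)+bw(x),\qquad\text{where } x-p=ae_1+be_2,
\]
for any point $p$. Put
\[
\LL v=-\pi\sum_i\partial_i(\cot\theta_i\,\partial_iv).
\]
By the cotangent formula, $\int v\LL v$ is $\pi$ times the Dirichlet integral of this complex structure. So \emph{harmonic} means $\LL v=0$. For an open set $L'\subset L$, let $G_{L'}$ be the Dirichlet Green function of $\LL$. Its singularity is $-\frac1{2\pi^2}\log|x-y|$. The \emph{Dirichlet GFF} on $L$ is the centered Gaussian field with covariance $G_L$. For symmetric $L'$ put
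\[
G^+_{L'}(x,y)=G_{L'}(x,y)+G_{L'}(x,\bar y).
\]

The angles $\theta_i$ are harmonic. So are the positive functions
\[
Y_i=\frac{\sin\theta_j\sin\theta_k}{\pi\sin\theta_i},
\]
since $\pi Y_1,\pi Y_2,\pi Y_3$ are the imaginary parts of $-1/z,\ 1/w,\ z$. From $\pi Y_i=(\cot\theta_j+\cot\theta_k)^{-1}$ and $\partial_1+\partial_2+\partial_3=0$ one gets
\[
\partial_iY_i-\partial_j\partial_k\hh=-Y_i\sum_l\partial_l\log\sin\theta_l
\]
for any smooth function with positive angles in place of $\hh$. Let $\dot Y_i$ be the gradient of $Y_i$ with respect to the slope $\nabla\hh$. Linearizing at the limit shape and taking adjoints gives
\begin{equation}\label{e:adj}
\dv(\dot Y_i\,\partial_i\chi)-\partial_j\partial_k\chi=-\LL(Y_i\chi).
\end{equation}

\subsection{Local statistics}
Index the black and the white triangles by $\mathbb Z^2$ so that white $y$ meets black $y$, $y+(1,0)$, $y+(0,1)$ across edges of directions $e_3,e_1,e_2$. We identify an index with the position of its triangle, and write $|\alpha|=|\alpha_1|+|\alpha_2|$ and $\zeta^\alpha=z^{\alpha_1}w^{\alpha_2}$. Let $K$ be the white-to-black adjacency matrix of a tileable region without holes. The probability of the lozenges $(x_a,y_a)$ is $\det[K^{-1}(x_a,y_b)]$.

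The Gibbs measure with parameter $z$ is given by the same formula with $\Gamma_z(x-y)$ in place of $K^{-1}(x,y)$ \cite{KOS}. Here $\Gamma_z(\alpha)$ is the average of $s^{\alpha_1}t^{\alpha_2}/(1+s+t)$ over $|s|=|z|$, $|t|=|w|$. This kernel inverts $K$ on the whole plane, and
\begin{equation}\label{e:gamma}
|\Gamma_z(\alpha)|\le C|\zeta^\alpha|,\qquad d\Gamma_z(\alpha)=-\frac1\pi\im\Big(\zeta^\alpha\frac{dz}{zw}\Big),
\end{equation}
with $C$ locally uniform in $z$. We need three standard facts.
\begin{itemize}
\item Every finite pattern occurring in a tiling of the plane has positive probability.
\item For $\alpha^{(1)}=(-1,1)$, $\alpha^{(2)}=(1,-1)$, $\alpha^{(3)}=(1,1)$ we have $\Gamma_z(\alpha^{(i)})=-Y_i$.
\item For each unit vector $e\in\mathbb Z^2$ we have $\limsup_{\ell\to\infty}|\Gamma_z(\ell e)|^{1/\ell}=|\zeta^e|$.
\end{itemize}
The last one follows from $\Gamma_z(\ell,0)+\Gamma_z(\ell+1,0)=\im(z^\ell)/(\pi\ell)$ for $\ell\ne0$, and its analogue for $w$.

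\begin{proposition}[\cite{Ag}]\label{p:ag}
Let simply connected tileable regions and their boundary heights converge after scaling to a piecewise smooth Jordan domain with boundary data. Suppose that $x_N/N$ tends to a point $x$ of the liquid region. Then the uniform tiling around $x_N$ converges locally to the Gibbs measure with parameter $z(x)$.
\end{proposition}

\section{Tower identities}\label{s:towers}

In this section $(D,\gamma)$ is an arbitrary system.

\subsection{The identities}
An \emph{$i$-interval} is a set $I=\{x-de_i,\dots,x-e_i,x\}\subset D$ with $d\ge0$. Its top is $x$ and its bottom is $x-de_i$. Let $M_I^+$ be the event that the edges inside $I$ are tight and all edges entering $I$ are slack. Define $M_I^-$ in the same way with the edges leaving $I$. The tower move $h\mapsto h+\one_I$ is a bijection from $M_I^+$ to $M_I^-$. Summing over $i$-intervals, put
\[
T_i(y)=\sum_{I\ni y}\PP(M_I^+).
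\]
For an edge $(x,x+e_i)$ of the closed left half-plane and a vertex $m$ on the axis, let
\begin{align*}
\square_ih(x)&=h(x-e_j)+h(x-e_k)-h(x)-h(x+e_i),\\
\square_0h(m)&=h(m-e_1)+h(m+e_1)-2h(m).
\end{align*}
If the edge lies on the axis, $h(x-e_3)$ is read as $h(x-e_2)$.

\begin{lemma}\label{l:tower}
We have
\begin{align}
\square_ih(x)&=\sum_{\substack{i\text{-intervals}\\ \text{with top }x}}\one_{M_I^+}-\sum_{\substack{i\text{-intervals}\\ \text{with bottom }x+e_i}}\one_{M_I^-}+\beta,\label{e:bulk}\\
\square_0h(m)&=\sum_{\substack{2\text{-intervals}\\ \text{with top }m}}\one_{M_I^+}-\sum_{\substack{3\text{-intervals}\\ \text{with bottom }m}}\one_{M_I^-}+\beta.\label{e:axis}
\end{align}
In each case $\beta$ is an increasing function of the active heights. It vanishes unless a run in the direction concerned, possibly empty, joins $x$, $x+e_i$ or $m$ to a fixed vertex.
\end{lemma}

\begin{proof}
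If $x$ and $x+e_i$ are both fixed, take $\beta=\square_ih(x)$. Otherwise put
\[
a(x)=\omega_j(x-e_j)\,\omega_k(x-e_k),\qquad b(x)=\omega_j(x)\,\omega_k(x).
\]
Each of the two triangles on the edge has one slack side, which gives
\[
a(x)-b(x+e_i)=\omega_j(x-e_j)-\omega_j(x+e_i)=\square_ih(x).
\]
Suppose that $x$ is active, $a(x)=1$, and $(x-e_i,x)$ is tight. Then
\[
h(x-e_i-e_j)\ge h(x-e_j)-\tfrac13=h(x-e_i)+\tfrac23,
\]
and likewise for $k$. So $a(x-e_i)=1$.

On the event $a(x)=1$, follow the run from $x$ in direction $-e_i$. If it stays in $D$, it is the unique interval with top $x$ for which $M_I^+$ holds. Otherwise it reaches the first fixed vertex $p=x-de_i$. This second case is the increasing event
\[
h(x-e_j),\ h(x-e_k)\ \ge\ h(p)+\tfrac{d+2}3 .
\]
In the same way $b(x+e_i)$ is the second sum in \eqref{e:bulk} plus the indicator of a decreasing event. This proves \eqref{e:bulk}.

For \eqref{e:axis} we may assume that $m$ is active. Then $\square_0h(m)=a^*-b^*$, where
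\[
a^*=\omega_1(m-e_1)(1-\omega_1(m)),\qquad b^*=\omega_1(m)(1-\omega_1(m-e_1)).
\]
The only edges entering $m$ come from $m-e_1$ and $m-e_2$. If $a^*=1$ and the second edge is tight, then $h(m+e_1)=h(m+e_3)=h(m)+\frac13$. So $a(m-e_2)=1$ for the direction $i=2$. Conversely, $M_I^+$ for a $2$-interval with top $m$ forces $a^*=1$. Thus $a^*$ is the first sum in \eqref{e:axis} plus the indicator of the increasing event
\[
h(m-e_1)\ge h(p)+\tfrac{d+2}3,\qquad h(m+e_1)\ge h(p)+\tfrac{d+1}3,
\]
where $p=m-de_2$ is the first fixed vertex. To treat $b^*$, reflect in a horizontal line and change the sign of $h$.
\end{proof}

Identity \eqref{e:axis} joins a line in direction $e_2$ to its reflection at the free side. Let the lines through $x$ in directions $e_2,e_3$ meet the axis at $s_2(x)e_1$ and $s_3(x)e_1$. Writing $\Delta$ for the second difference, we have for any $\phi$
\begin{equation}\label{e:broken}
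\sum_{i=2,3}\sum_x\phi(s_i(x))\square_ih(x)+\sum_s\phi(s)\square_0h(se_1)=\sum_x\big(\Delta\phi(s_2(x))+\Delta\phi(s_3(x))\big)h(x).
\end{equation}
Off the axis the coefficients agree directly. At $se_1$ the three terms on the left contribute $\phi(s-1)-\phi(s)$, $\phi(s+1)-\phi(s)$ and $\Delta\phi(s)$.

\subsection{Defects}
Let $y$ be an active vertex off the axis. Split it into $y^+$, joined to $y+e_i,\ y-e_j,\ y-e_k$, and $y^-$, joined to the other three neighbours. An \emph{$i$-defect} is a height function on the split graph which has the prescribed fixed values and satisfies $h(y^+)=h(y^-)+1$. Equivalently, it is a tiling with two opposite triangles at $y$ removed. Their indices differ by $\alpha^{(i)}$.

Given $h\in M_I^+$ with $y\in I$, raise $y^+$ and the part of $I$ above it. The result is an $i$-defect. The interval $I$ is recovered as the union of the maximal runs going up from $y^+$ and down from $y^-$. So if $Z_i$ counts $i$-defects and $Z$ counts height functions, then
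\begin{equation}\label{e:defect}
T_i(y)\le Z_i/Z.
\end{equation}

\begin{lemma}\label{l:swap}
At most one of $T_1(y),T_2(y),T_3(y)$ exceeds $4$.
\end{lemma}

\begin{proof}
If one of the two edges at $y$ in direction $e_i$ is slack, then $y^\pm$ can be merged into a height function. This accounts for at most $2Z$ defects. Let $Z_i^*$ count the others. With $a=h(y^-)$, they take the values $a+\frac43$ at $y+e_i$ and $a-\frac13$ at $y-e_i$. For $l\ne i$ they take the values $a+\frac13$ at $y+e_l$ and $a+\frac23$ at $y-e_l$.

Take such an $i$-defect $h$ and such a $j$-defect $h'$, with parameters $a,a'$, and delete $y$. Put $c=a-a'$. The difference $h-h'$ is an integer, changes by at most $1$ along edges, and vanishes at fixed vertices. It equals $c+1$ at the adjacent vertices $y+e_i$ and $y-e_j$, and is at most $c$ at the other neighbours of $y$.

Suppose $c\ge0$. The component of $\{h-h'>c\}$ containing $y+e_i$ has no fixed vertex. On it, replace $(h,h')$ by $(h'+c,h-c)$. The new functions extend to height functions by the values $a$ and $a'+1$ at $y$. This map is injective, since the same set is now the component of $y+e_i$ where the difference is less than $c$. For $c<0$ exchange the roles of $i$ and $j$. Hence $Z_i^*Z_j^*\le2Z^2$, and \eqref{e:defect} gives the claim.
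\end{proof}

\subsection{A covariance bound}

\begin{proposition}\label{p:bound}
In every system, for every $y$ off the axis and every vertical line $\ell$,
\begin{align}
\sum_{x\in\ell}\Cov(h(x),h(y))&\le CN\,T_1(y),\label{e:column}\\
\sum_{x}\Cov(h(x),h(y))&\le CN^2\min\big(T_1(y),T_2(y)+T_3(y)\big).\label{e:barrier}
\end{align}
The left side of \eqref{e:barrier} is at most $CN^2$ for all $y$, and $\Var\langle h,f\rangle\le C\|f\|_2^2$.
\end{proposition}

\begin{proof}
The tower move gives
\[
\Cov(\one_{M_I^+}-\one_{M_I^-},h(y))=-\one_{y\in I}\,\PP(M_I^+),
\]
and FKG gives $\Cov(\beta,h(y))\ge0$. Number the vertical lines $n=0,1,\dots$ starting from the axis, and let $\ell$ have number $n_0$. Sum \eqref{e:bulk} over vertical edges with weight $CN-\max(n,n_0)$, halved on the axis. The weight is positive near $R_N$, and the left sides add up to $-\sum_{x\in\ell}h(x)$. Taking the covariance with $h(y)$ proves \eqref{e:column}, and with it the first bound in \eqref{e:barrier}. The second follows in the same way from \eqref{e:broken} with $\phi(s)=CN^2-s^2$.

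By Lemma~\ref{l:swap} the minimum is at most $8$. Let $V=\sum_xh(x)$. For $y$ on the axis, comparison with a neighbour gives $\Cov(V,h(y))\le CN^2+\sqrt{\Var V}$. Summing over all $y$ shows that $\Var V\le CN^4$. So the covariance matrix has nonnegative entries and row sums $O(N^2)$, which gives the last claim.
\end{proof}

\section{Asymptotics I: inside the liquid region}\label{s:interior}

Fix a closed hexagon $H\subset L^-$ with sides in the lattice directions and center $x_0$. Let $H_N$ be a lattice hexagon approximating $NH$. In this section the active vertices are the interior vertices of $H_N$. Boundary heights determine a hexagon with dents, whose matrix we call $K$.

\subsection{Bounds on the inverse Kasteleyn matrix}

\begin{lemma}\label{l:gauge}
Let the boundary heights be close, and let $y/N$ range over a compact subset of the interior of $H$. The following hold uniformly in $y$.
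\begin{enumerate}
\item[(a)] $K^{-1}(y+\alpha,y)-\Gamma_{z(y/N)}(\alpha)\to0$ if $\alpha$ is a fixed vector on a coordinate axis or one of the $\alpha^{(i)}$.
\item[(b)] At the vertex between the triangles $y+\alpha^{(i)}$ and $y$ we have
\[
T_i=-K^{-1}(y+\alpha^{(i)},y)+O(Ne^{-N}).
\]
In particular $T_i-Y_i(y/N)\to0$.
\item[(c)] For each $\eta>0$ there are $C,\delta>0$, independent of the boundary heights, such that for large $N$ and $|x-y|\le\delta N$,
\[
|K^{-1}(x,y)|\le Ce^{\eta|x-y|}\,|\zeta(y/N)^{x-y}|.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Join white $y$ to black $y+\alpha$ by a zigzag path of triangles, or by half of a hexagon. Consider the probability that the alternate lozenges covering this path are present. It is a determinant, affine in $K^{-1}(y+\alpha,y)$, and its other entries belong to shorter paths. Up to sign, the coefficient of this entry is the probability of the complementary lozenges of the path, which has a positive limit. Now use Proposition~\ref{p:ag} and induction on the length.

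(b) The two triangles are opposite on a face of the dual graph, so the entry equals $-Z_i/Z$. A defect whose two runs avoid the boundary comes from a pair $(h,I)$, by lowering the upper run. The two runs cannot both reach the boundary, since the boundary heights are close. If exactly one does, we move the other by one unit to close the defect. This gives a height function with a run of length $cN$, and it has $O(N)$ preimages. Apply $(\ast)$.

(c) Let $Z(x,y)$ count the tilings with black $x$ and white $y$ removed. If $x'$ is adjacent to $y'$, then
\begin{equation}\label{e:switch}
Z(x,y')\,Z(x',y)\le2Z\cdot Z(x,y).
\end{equation}
To see this, superpose two tilings and switch them along the path starting at $x$. If the path ends at $x'$, we get tilings missing $\{x',y'\}$ and $\{x,y\}$. If it ends at $y'$, we get a full tiling and one missing all four triangles. In both cases add the lozenge $x'y'$.

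Put $m(x,y)=Z(x,y)/2Z$. Then $m(x,y)\ge\frac12|K^{-1}(x,y)|$, $m(x,x)\le1$ and $m(x,y)m(y,v)\le m(x,v)$. Let $e$ be a unit vector. By (a) and \eqref{e:switch}, $m(y+e,y)\ge c$. Given a point $\xi$, we can also choose $\ell$ such that
\[
m(y+\ell e,y)\ge e^{-\eta\ell/2}|\zeta(\xi)^{\ell e}|
\]
for $y/N$ near $\xi$ and $N$ large. Any displacement is a sum of such long steps and boundedly many unit steps. Hence $m(y,x)\ge ce^{-\eta|x-y|/2}|\zeta(\xi)^{y-x}|$ near $N\xi$. Finally use $m(x,y)\le1/m(y,x)$ and compactness.
\end{proof}

\subsection{Rigidity of rank-one kernels}
Part (c) allows subexponential factors. The next lemma will remove them from kernels of rank one. Fix $z_0$ in the upper half-plane and write $r^\alpha=|\zeta_0^\alpha|$. Let
\[
\|f\|_x=\max\big(|f(x)|,|f(x+(1,0))|\big).
\]

\begin{lemma}\label{l:rigid}
There is $\varepsilon=\varepsilon(z_0)>0$ with the following property. Let $n\to\infty$, and let $f=f_n$, $g=g_n$ be real functions on $\{|x|\le n\}$ with $Kf=0$ and $gK=0$. Let $\xi\mapsto z(\xi)$ be a continuous map from $\{|\xi|\le1\}$ to the upper half-plane. Assume that
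\begin{enumerate}
\item[(i)] $|f(x)g(y)|\le Ce^{\varepsilon|x-y|}r^{x-y}$ for all $x,y$;
\item[(ii)] $|f(x)g(y)|\le e^{o(\sqrt n)}|\zeta(\xi)^{x-y}|$ whenever $y/n\to\xi$ and $x-y=O(\sqrt n)$.
\end{enumerate}
Then there are a subsequence and a continuous function $\Pi$ on $\{|\xi|<\frac1{10}\}$ such that, for every $\alpha$,
\[
f(x+\alpha)g(x)\longrightarrow\re\big(\Pi(\xi)\zeta(\xi)^\alpha\big)
\]
weakly as a function of $\xi=x/n$. Moreover, if $x/n\to\xi$, then every limit point of $\|f\|_{x+\alpha}\|g\|_x$ is comparable to $|\Pi(\xi)\zeta(\xi)^\alpha|$, with constants depending only on $z_0$.
\end{lemma}

\begin{proof}
Let $O_\rho$ be the set of $z\in\mathbb C$ for which both $\log|z/z_0|$ and $\log|w/w_0|$ lie in $(-\rho,\rho)$, where $w=-1-z$. For small $\rho$ it consists of two small sets $O^\pm_\rho$ around $z_0$ and $\bar z_0$. Fix a small $\rho$, and put $\varepsilon=\rho/100$ and $\kappa=8\varepsilon$. Normalize $\max|f(x)|r^{-x}=1$. Then $|g(y)|\le Ce^{2\varepsilon n}r^{-y}$.

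\emph{Step 1: a superposition of exponentials.} Extend $f$ by zero. Then $f(x)=\sum_y\Gamma_{z_0}(x-y)Kf(y)$, where only $|y|=n+O(1)$ contributes. For each such $y$, move $z_0$ to a point $z_y$ by changing $(\log|z|,\log|w|)$ linearly by $\kappa(\operatorname{sgn}y_1,\operatorname{sgn}y_2)$. By \eqref{e:gamma},
\[
|\Gamma_{z_y}(x-y)|\le Cr^{x-y}e^{\kappa|x|-\kappa|y|}.
\]
Also $\Gamma_{z_0}-\Gamma_{z_y}$ is an integral of exponentials along this path and its conjugate, where $|\zeta^{-y}|\le r^{-y}$. So for $|x|\le n/2$,
\[
f(x)=\tilde f(x)+O(ne^{-\kappa n/2}r^x),\qquad \tilde f(x)=\int\zeta^x\,d\mu(z),
\]
for a complex measure $\mu$ on $\overline{O_\kappa}$ of total variation $O(n)$. Similarly $g$ is approximated by $\tilde g(y)=\int\zeta^{-y}d\mu'(z)$, with an extra factor $e^{2\varepsilon n}$ in both bounds. Thus
\[
f(x)g(y)-\tilde f(x)\tilde g(y)=O(e^{-\varepsilon n}r^{x-y}),\qquad |x|,|y|\le n/2.
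\]
Let $f_+,g_+$ be the integrals over the upper half-plane. Then $\tilde f=2\re f_+$ and $\tilde g=2\re g_+$.

\emph{Step 2: holomorphic multipliers.} For $\phi$ bounded and holomorphic on $O_{2\rho}\times O_{2\rho}$, put
\[
[\phi](x,y)=\iint\phi(z,z')\,\zeta^x\zeta'^{-y}\,d\mu(z)\,d\mu'(z').
\]
Apply Cauchy's formula in each variable on $\partial O_{3\rho/2}$. This contour consists of arcs of circles centered at $0$ and $-1$. On each arc expand the kernel in powers of $z^{\pm1}$ or $w^{\pm1}$. We obtain
\[
[\phi](x,y)=\sum_{\alpha,\alpha'}c_{\alpha\alpha'}\tilde f(x+\alpha)\tilde g(y+\alpha'),\qquad |c_{\alpha\alpha'}|\le C\|\phi\|_\infty\, r^{\alpha'-\alpha}e^{-\rho(|\alpha|+|\alpha'|)}.
\]
Use (i) for the terms with $|\alpha|,|\alpha'|\le n/4$. Bound the other terms by the total variations of $\mu,\mu'$. They are exponentially small because $(\rho-\kappa)/4>2\varepsilon+\kappa/2$. Hence
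\begin{equation}\label{e:mult}
|[\phi](x,y)|\le C\|\phi\|_\infty e^{\varepsilon|x-y|}r^{x-y},\qquad |x|,|y|\le n/4.
\end{equation}

\emph{Step 3: slow and oscillating parts.} On $O^+_{2\rho}\times O^-_{2\rho}$ the function $\phi=(z/z'-1)^{-1}$ is bounded. Extend it by zero to the other components. With $e=(1,0)$,
\[
f_+(x)\overline{g_+(y)}=[\phi](x+e,y+e)-[\phi](x,y).
\]
So $f_+(x+\alpha)\overline{g_+(x)}\to0$ weakly.

On $O^+_{2\rho}\times O^+_{2\rho}$ write $(\zeta/\zeta')^x=e^{\tau(x_1+vx_2)}$ with $\tau=\log(z/z')$. The function $v$ is holomorphic and close to $z_0/(1+z_0)$, which has positive imaginary part. Cauchy's formula in the variable $x_1+vx_2$, for real $x$, gives
\[
\tau=\frac1{2\pi\ii}\oint_{|x|=n/10}\frac{e^{\tau(x_1+vx_2)}\,d(x_1+vx_2)}{(x_1+vx_2)^2}.
\]
Round the points of the contour to lattice points $x_t$. For any unit vector $e$ this yields
\[
(\zeta/\zeta')^e-1=\frac1n\int_0^1\phi_t\cdot(\zeta/\zeta')^{x_t}\,dt,
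\]
with uniformly bounded holomorphic $\phi_t$. By \eqref{e:mult}, the function $f_+(x+\alpha)g_+(x)$ is bounded and has increments $O_\alpha(1/n)$ on $|x|\le n/8$. Along a subsequence it converges uniformly to a continuous function $\Pi_\alpha(\xi)$.

\emph{Step 4: the exponent.} The product form gives $\Pi_{\alpha+\alpha'}\Pi_0=\Pi_\alpha\Pi_{\alpha'}$. Where $\Pi_0=0$, all $\Pi_\alpha$ therefore vanish. At any other point $\xi$ we have $\Pi_\alpha=\Pi_0\lambda^\alpha$ with $1+\lambda_1+\lambda_2=0$. By \eqref{e:mult}, $\lambda_1\in\overline{O_\varepsilon}$, so $\lambda_1$ is bounded away from the real line.

Whenever $x/n\to\xi$, we have $f_+(x+e)/f_+(x)\to\lambda^e$ and $g_+(x+e)/g_+(x)\to\lambda^{-e}$. It follows that $\|\tilde f\|_x\asymp|f_+(x)|$ and $\|\tilde g\|_x\asymp|g_+(x)|$. With $\ell=\lfloor\sqrt n\rfloor$ we get
\[
\|f\|_{x+\ell e}\|g\|_x=|\lambda^e|^\ell e^{o(\ell)}.
\]
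Now (ii) gives $|\lambda^e|\le|\zeta(\xi)^e|$ for all four unit vectors. So $\lambda$ is $\zeta(\xi)$ or its conjugate. Both claims follow, with $\Pi=2\Pi_0$ or $\Pi=2\overline{\Pi_0}$ respectively.
\end{proof}

\subsection{The response to one boundary cube}
Write $\nabla U(y)$ for the linear form with values $U(y+e_l)-U(y)$ on $e_l$, $l=1,2$.

\begin{proposition}\label{p:cube}
There is a ball $B$ around $x_0$ with the following property. Take two close sequences of boundary heights on $\partial H_N$, the second obtained from the first by raising one vertex. Put $U=\E'h-\E h\ge0$. If $\psi_N$ are supported in $B$ and converge uniformly to a continuous function, then
\[
\sum_y\psi_N(y/N)\Big(T_i'(y)-T_i(y)-\dot Y_i(y/N)\cdot\nabla U(y)\Big)=o\Big(N^{-1}\sum_yU(y)+N^{-8}\Big).
\]
\end{proposition}

\begin{proof}
Raising a vertex on a side moves one dent. Raising a corner adds or removes two dents of opposite colors. So $K'$ arises from $K$ by replacing one row or column, or by adding or deleting one of each. In all cases, away from the boundary,
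\[
K'^{-1}(x,y)-K^{-1}(x,y)=f(x)g(y),\qquad Kf=0,\quad gK=0.
\]
Take $z_0=z(x_0)$ in Lemma~\ref{l:rigid}. By Lemma~\ref{l:gauge}(c) there is a ball $B'$ around $x_0$ such that
\begin{equation}\label{e:half}
|f(x)g(y)|\le Ce^{\varepsilon|x-y|/2}r^{x-y},\qquad |\zeta(\xi)^\alpha|\ge e^{-\varepsilon|\alpha|/2}r^\alpha
\end{equation}
for $x,y\in NB'$ and $\xi\in B'$. Let $d(x,y)$ be the distance from $\{x/N,y/N\}$ to the complement of $B'$. Put
\[
\mathfrak m=\max_{x,y}\,d(x,y)^{20}e^{-\varepsilon|x-y|}r^{y-x}|f(x)g(y)|,\qquad a=N^{-3}\sum U+N^{-10}.
\]

We claim that $\mathfrak m=O(a)$. Suppose instead that $\mathfrak m/a\to\infty$ along a subsequence. Let $(x_*,y_*)$ attain the maximum, and write $d=d(x_*,y_*)$ and $\alpha_*=x_*-y_*$. Since $\mathfrak m\ge N^{-10}$, \eqref{e:half} gives $d\ge cN^{-1/2}$ and $|\alpha_*|=O(\log N)$. Apply Lemma~\ref{l:rigid} with $n=\lfloor dN/2\rfloor$ to
\[
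f^*(x)=f(x_*+x)/f(x_*),\qquad g^*(y)=g(y_*+y)/g(y_*).
\]
Condition (i) holds by maximality. Condition (ii) holds by Lemma~\ref{l:gauge}(c), once $y_*/N$ and $n/N$ converge, because the normalization and the shift $\alpha_*$ cost only a power of $N$. As $f^*(0)g^*(0)=1$, we get $\Pi(0)\ne0$.

Suppose that $|\alpha_*|\to\infty$. Along a subsequence, some unit vector $e$ satisfies $|\alpha_*+\ell e|=|\alpha_*|-\ell$ for each fixed $\ell$ and large $N$. Maximality then gives $\|f^*\|_{\ell e}\|g^*\|_0\le Ce^{-\varepsilon\ell}r^{\ell e}$. The lemma and \eqref{e:half} give the lower bound $ce^{-\varepsilon\ell/2}r^{\ell e}$, which is a contradiction for large $\ell$.

So we may assume that $\alpha_*$ is constant. For $\alpha=0$ and $\alpha=(1,0)$, the product $f(y+\alpha)g(y)$ is the change of a lozenge probability. Hence it is a lattice derivative of $-U$. Divided by $f(x_*)g(y_*)$, it converges weakly on scale $n$ to $\re(\Pi\zeta^{\alpha-\alpha_*})$. One of these two limits is nonzero at $0$, since $z$ is not real. Summation by parts against a bump function gives
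\[
n^2|f(x_*)g(y_*)|\le Cn^{-1}\sum U.
\]
Thus $\mathfrak m\le Cd^{20}n^{-3}\sum U\le Ca$. This contradiction proves the claim.

Now Lemma~\ref{l:rigid} applies to $fg/a$ on half of $NB'$. On a smaller ball $B$, and along a subsequence, the change of $K^{-1}(y+\alpha,y)$ divided by $a$ is bounded and tends weakly to $\re(\Pi\zeta^\alpha)$. By \eqref{e:gamma}, this equals $d\Gamma_z(\alpha)$ for a variation $dz$ that does not depend on $\alpha$. The entries for adjacent triangles show that the corresponding variation of the slope is the limit of $\nabla U/a$. By Lemma~\ref{l:gauge}(b), the limit of $(T_i'-T_i)/a$ is the corresponding variation of $Y_i$. This is the assertion.
\end{proof}

\section{Asymptotics II: the boundary conditions}\label{s:boundary}

\subsection{Monotone pairs}
Let $\Omega'\subset\Omega$ be open and symmetric, and put $L'=L\cap\Omega'$. We say that the active sets $D_N$ \emph{converge to} $\Omega'$ if two conditions hold after scaling by $1/N$. Each compact subset of $\Omega'$ eventually contains no fixed vertex of the closed left half-plane. Each neighbourhood of $\overline{\Omega'}$ eventually contains all active vertices.

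Let $S$ be a closed symmetric set. A \emph{monotone pair on $\Omega'$ with source $S$} consists of such sets $D_N$, numbers $\lambda_N\in[N^{-2},1]$, and coupled concentrated height functions $h\le h'$ on $R_N$, with the following properties.
\begin{itemize}
\item The functions $u_N=\E(h'-h)/\lambda_N$ are uniformly bounded.
\item Let $A$ be compact and disjoint from $S$, and let $N$ be large. Each of $h,h'$ is uniform on $NA\cap D_N$ given its other values. Also $h=h'$ on $NA\setminus D_N$, outside an event of probability $O(e^{-N})$.
\end{itemize}
A \emph{response} is a subsequential weak-$*$ limit $u$ of $u_N([N\,\cdot\,])$, extended evenly. It vanishes outside $\overline{\Omega'}\cup S$.

\begin{proposition}\label{p:flux}
Let $\chi\ge0$ be smooth, with compact support in the open left half-plane and disjoint from $S$. Suppose that $\supp\partial_i\chi\cap\overline{\Omega'}\subset L'$. Then every response satisfies
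\[
\Lambda_i(\chi,u):=\int_{L'}u\,\dv(\dot Y_i\,\partial_i\chi)-\int u\,\partial_j\partial_k\chi\ \ge\ 0.
\]
Equality holds if $\supp\chi\subset L'$.
\end{proposition}

\begin{proof}
Take expectations in \eqref{e:bulk} for $h'$ and $h$, subtract, and sum with weights $\chi(x/N)/\lambda_N$. Let $A$ be a compact neighbourhood of $\supp\chi$ that avoids $S$.

Consider a run through active vertices which starts in $N\supp\chi$ and leaves $NA$. It has macroscopic length and crosses $N\supp\partial_i\chi$ inside $NL'$. By $(\ast)$, such runs are negligible. For intervals inside $NA$ we have $\PP(M_I^-)=\PP(M_I^+)$ under both laws. So, up to negligible terms, the two sums in \eqref{e:bulk} contribute $T_i(x)-T_i(x+e_i)$. The terms $\beta$ are larger for $h'$, since the fixed heights agree in $NA$. Therefore
\begin{equation}\label{e:flux}
\sum_x\chi(\tfrac xN)\square_iu_N(x)-\sum_x\big(\chi(\tfrac xN)-\chi(\tfrac{x-e_i}N)\big)\frac{T_i'(x)-T_i(x)}{\lambda_N}\ \ge\ o(1).
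\end{equation}
If $\supp\chi\subset L'$, the terms $\beta$ are negligible too, and the left side is $o(1)$. The first sum tends to $-\int u\,\partial_j\partial_k\chi$.

For the second sum, use a partition of unity subordinate to the balls of Proposition~\ref{p:cube}, and condition on the boundary of each hexagon. One can pass from $h$ to $h'$ by raising one vertex at a time: always raise a lowest vertex among those where the two differ. This takes $O(N^2)$ steps on the boundary of the hexagon. Outside a negligible event, all intermediate functions are within $\delta_NN$ of the limit shape, for one sequence $\delta_N\to0$. Proposition~\ref{p:cube} holds for every close sequence, so it holds uniformly over these steps.

Adding the steps and averaging, we may replace $(T_i'-T_i)/\lambda_N$ by $\dot Y_i\cdot\nabla u_N$ in \eqref{e:flux}. The error is
\[
o\Big(N^{-2}\sum u_N+N^{-7}\lambda_N^{-1}\Big)=o(1).
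\]
Summation by parts completes the proof.
\end{proof}

\subsection{The free side}

\begin{proposition}\label{p:neumann}
Every response is harmonic on $L'\setminus S$, including across the axis.
\end{proposition}

\begin{proof}
Off the axis this follows from Proposition~\ref{p:flux}, \eqref{e:adj} and Weyl's lemma. It remains to show that $\int_{L^-}u\LL v=0$ for even smooth $v$ supported near a point of the axis in $L'\setminus S$.

Let $\phi=v/(2Y_2)$ on the axis. Choose a smooth $\chi_2$, supported in $L'\setminus S$, which near the axis is the extension of $\phi$ constant in direction $e_2$. Let $\chi_3$ be its mirror image. Sum \eqref{e:bulk} with weights $\chi_i$ for $i=2,3$, and add \eqref{e:axis} with weight $\phi$.

The tower terms telescope along the broken lines. They leave only terms with $\partial_i\chi_i\ne0$, which lie at macroscopic distance from the axis. By \eqref{e:broken}, the coefficient of $u_N$ at each of the $O(N)$ vertices on the axis is $O(N^{-2})$. So the proof of Proposition~\ref{p:flux} and \eqref{e:adj} give
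\[
\int_{L^-}u\,\LL(Y_2\chi_2+Y_3\chi_3)=0.
\]
The function $v_0=v-Y_2\chi_2-Y_3\chi_3$ is even and vanishes on the axis. Hence it vanishes there to second order. If we cut it off within distance $\delta$ of the axis, its second derivatives stay bounded as $\delta\to0$. Since $u$ is bounded and harmonic off the axis, $\int_{L^-}u\LL v_0=0$.
\end{proof}

\subsection{The fixed boundary}
Call $\Omega'$ \emph{regular} if, with finitely many exceptions, each point of $\partial\Omega'$ is off the axis and has a neighbourhood in which $\Omega'$ is one side of a $C^1$ curve. Let $X$ be Brownian motion for the complex structure on $L'$. Limits along $X$ are taken as it leaves all compact subsets of $L'$.

\begin{proposition}\label{p:dirichlet}
Let $\Omega'$ be regular. Let $u$ be a response whose source is a compact subset of $L'$, or a finite set disjoint from $L'$. Then almost surely either $\sin\theta_i(X)\to0$ for all $i$, or $u(X)\to0$.
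\end{proposition}

\begin{proof}
\emph{Step 1: the exit point.} The nonnegative harmonic functions $\theta_i$ and $Y_i$ have finite limits along $X$. If exactly one angle $\theta_i$ tended to $0$, then $Y_i$ would tend to infinity. So either all the sines tend to zero, or all limiting angles $\theta_i^\infty$ are positive. We work on the second event.

The bounded holomorphic function $Q_0/(z+\ii)$ converges along $X$, and $z$ has a nonreal limit. Hence $X$ converges to a point $p\notin L'$. Proposition~\ref{p:ds} excludes $p\in\Omega'$, so $p\in\partial\Omega'$. A given point $q\notin L'$ is the limit with probability zero, because $\log|Q_q/(z+\ii)|$ along $X$ is a continuous local martingale bounded above. So we may assume that $p$ is a nonexceptional point of $\partial\Omega'$, outside $S$ and left of the axis. By the Markov property we may also assume that $X$ avoids $S$, and regard it as the motion in $L'\setminus S$. Then $u(X)$ has a limit $u^\infty$.

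\emph{Step 2: blow-up.} Take points $x_n\to p$ along the path. Let $q$ be one of the functions $\theta_i,u$, and let $q^\infty$ be its limit. The function
\[
x\mapsto\E_x(q^\infty-c)^2,\qquad c=q(x_n),
\]
is harmonic and dominates $(q-c)^2$. By martingale convergence its value at $x_n$ tends to zero almost surely. Fix such a path.

Let $p_n\in\partial\Omega'$ be nearest to $x_n$, at distance $r_n$. Rescale by $x\mapsto(x-p_n)/r_n$, so that $\Omega'$ converges to a half-plane $P$. Suppose the above majorants tend to zero at points converging to $\xi\in P$. By Proposition~\ref{p:ds}, a ball around $\xi$ of radius comparable to its distance from $\partial P$ is liquid, and $\LL$ is uniformly elliptic there. By Harnack's inequality the majorants tend to zero on half of that ball.

Chaining such balls gives $\theta_i\to\theta_i^\infty$ and $u\to u^\infty$ locally uniformly in $P$. By elliptic regularity the derivatives of $\theta_i$ converge too. Since $\hh$ is Lipschitz, its rescalings converge to an affine function up to the boundary. Let $\sigma$ be the slope of this function, and let $\LL_\infty$ be the limiting operator, which has constant coefficients.

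\emph{Step 3: splitting the response.} Choose $e_i$ not parallel to $\partial P$. Let $\kappa\ne0$ be a linear form vanishing on $e_i$, so small that the slope $\sigma-\kappa$ has positive angles. For fixed $n$, let $\gamma_N$ be a height function on the plane within $O(1)$ of
\[
x\mapsto N\hh(p_n)+(\sigma-\kappa)(x-Np_n).
\]
Put $h''=\max(h,\min(h',\gamma_N))$. Let $B_n=B(p_n,r_n)$, and resample $h\le h''\le h'$ on $D_N\cap NB_n$, keeping their order. The laws of $h$ and $h'$ do not change. Both $(h,h'')$ and $(h'',h')$ are monotone pairs whose source is the complement of $B_n$ and its mirror image. Their responses are nonnegative and add up to $u$.

Now rescale these responses and let $n\to\infty$ along a subsequence. We obtain bounded functions $v_1,v_2$. On the half-disc $B^+=B(0,1)\cap P$ they are $\LL_\infty$-harmonic and satisfy $v_1+v_2=u^\infty$. On the other half of the disc they vanish.

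\emph{Step 4: both pieces are constant.} Choose linear coordinates $(s,t)$ in which $P=\{t>0\}$ and $-\LL_\infty$ is a multiple of the Laplacian $\nabla^2$. At least two directions $e_l$ are not parallel to $\partial P$. They are parallel to vectors $(c_l,1)$ with distinct $c_l$. Let
\[
\chi=\phi(s-c_lt)\,\psi(t),
\]
where $\phi,\psi\ge0$ are supported near $0$ and $\psi=1$ near $0$. For large $n$, Proposition~\ref{p:flux} applies to the rescaled $\chi$. In the limit it gives $\int_Pv_a\nabla^2\chi\ge0$ for $a=1,2$.

For harmonic $v$ which is smooth up to the boundary, Green's formula reads
\[
\int_Pv\,\nabla^2\chi\,ds\,dt=\int_{t=0}\phi\,(\partial_tv-c_l\partial_sv)\,ds.
\]
This vanishes for the constant $v_1+v_2$. So both inequalities are equalities.

Mollify $v_a$ in the variable $s$. The result is harmonic and all its $s$-derivatives are bounded, so it is smooth up to the boundary. On a boundary segment it satisfies $\partial_tv=c_l\partial_sv$ for two values of $c_l$. Its gradient therefore vanishes on that segment, and it is constant. Hence $v_1$ and $v_2$ are constant on $B^+$.

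\emph{Step 5: the constants vanish.} Fix a small $\delta>0$, and take $n$ large and then $N$ large. Let
\[
A_n=B(p_n,2r_n)\cap\{\kappa(x-p_n)>\delta r_n\}.
\]
By concentration, $\gamma_N<h$ at the active vertices of $NA_n$, outside an event of probability $O(e^{-N})$. So $h''=h$ on $NA_n$ before the resampling. It follows that $(h,h'')$ is also a monotone pair on $\Omega'\cap B_n$ whose source is the complement of $A_n$, with mirror images understood.

Apply Proposition~\ref{p:flux} to a function of $\kappa$, cut off outside $\overline{B_n}$. In the limit we get
\[
v_1\int_{B^+}\phi''(\kappa(x))\,dx\ge0\qquad\text{for all smooth }\phi\ge0\text{ supported in }(\delta,\infty).
\]
Thus $v_1$ times the length of the chord $B^+\cap\{\kappa=c\}$ is convex in $c>\delta$. But this length is strictly concave for $c$ near $0$. Hence $v_1=0$. The same argument on $\{\kappa<-\delta\}$, where $h''=h'$ before the resampling, gives $v_2=0$. So $u^\infty=0$.
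\end{proof}

\section{Convergence to the Gaussian free field}\label{s:gff}

We first find the variance, in a form that also covers conditioned tilings.

\begin{proposition}\label{p:var}
Let $D_N$ converge to a regular set $\Omega'$, and let $\gamma_N$ be close. In the systems $(D_N,\gamma_N)$, for every $f\in L^2(L^-)$,
\[
\Var\langle h,f\rangle\longrightarrow\iint_{L'^-\times L'^-}G^+_{L'}(x,y)f(x)f(y)\,dx\,dy.
\]
\end{proposition}

\begin{proof}
Pass to a subsequence along which the measures $N^{-4}\sum\Cov(h(x),h(y))\,\delta_{(x/N,y/N)}$ converge. By Proposition~\ref{p:bound} the limit has bounded marginal densities. Write it as $C_y(dx)\,dy$, and extend each $C_y$ evenly.

Let $f\ge0$ be continuous with compact support in $L'^-$, and put $F=\langle h,f\rangle$. Let $h'$ have density $1+\lambda_N(F-\E F)$ with respect to the law of $h$, where $\lambda_N=c/N$ and $c$ is small. By FKG we can couple $h\le h'$. Here $u_N(x)=\Cov(h(x),F)$, which is bounded by Proposition~\ref{p:bound}. So this is a monotone pair whose source is $\supp f$ and its mirror image. Its response is
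\[
u_f=\int f(y)\,C_y\,dy.
\]

Apply Proposition~\ref{p:neumann} to a countable family of such $f$. For almost every $y\in L'^-$, it shows that $C_y$ is harmonic on $L'\setminus\{y,\bar y\}$. By \eqref{e:column} and Lemma~\ref{l:gauge}(b), $C_y$ has no atom at $y$. Since $C_y\ge0$, B\^ocher's theorem and the Riesz decomposition give, on $L'$,
\[
u_f=\int G^+_{L'}(\cdot,y)\,c(y)f(y)\,dy+H_f.
\]
Here $c\ge0$ does not depend on $f$, and $H_f$ is harmonic with $0\le H_f\le u_f$.

By \eqref{e:barrier} and Lemma~\ref{l:gauge}(b),
\[
u_f\le C\sqrt{Y_1(Y_2+Y_3)}\le C(\sin\theta_2+\sin\theta_3)\qquad\text{on }L'.
\]
Together with Proposition~\ref{p:dirichlet}, this shows that $u_f(X)\to0$ almost surely. Hence $H_f=0$.

To find $c$, take $\chi\ge0$ supported in $L'^-$ and equal to $1$ near $\supp f$. Repeat the proof of Proposition~\ref{p:flux} with $i=1$. The only change is that now
\[
\PP'(M_I^-)=\PP'(M_I^+)+\lambda_N\langle\one_I,f\rangle\,\PP(M_I^+).
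\]
After division by $\lambda_N$, the extra terms add up to $-\langle T_1,f\rangle+o(1)$. So $\Lambda_1(\chi,u_f)=-\int fY_1$. On the other hand, \eqref{e:adj} gives $\Lambda_1(\chi,u_f)=-\int cfY_1$. Thus $c=1$.

This proves the claim for continuous $f$ with compact support in $L'^-$. The bound $\Var\langle h,f\rangle\le C\|f\|_2^2$ extends it to $L^2(L'^-)$. The same bound shows that the part of $f$ outside $\Omega'$ contributes nothing, since $\partial\Omega'$ has area zero.
\end{proof}

\begin{theorem}\label{t:main}
In the setting of Section~\ref{s:prelim}, let $h$ be the height function of a uniformly random free boundary tiling of $R_N$. For $f_1,\dots,f_m\in L^2(L^-)$, the vector $(\langle h-\E h,f_a\rangle)_{a\le m}$ converges in distribution to the centered Gaussian vector with covariance
\[
\iint_{L^-\times L^-}\big(G_L(x,y)+G_L(x,\bar y)\big)f_a(x)f_b(y)\,dx\,dy.
\]
The covariances converge as well.
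\end{theorem}

\begin{proof}
By linearity it suffices to treat one variable $F=\langle h,f\rangle$. Its variance converges by Proposition~\ref{p:var}.

Let $\Omega^*$ be the interior of a symmetric finite union of closed squares contained in $L$, taken from a grid rotated by $45^\circ$. Let $\Omega^t$ be its part within distance $t$ of the axis, and put $s(t)=\iint G^+_{\Omega^t}ff$. These sets are regular.

First reveal all heights outside $N\Omega^*$. Then reveal the others one at a time, column by column from left to right. Let $\mathcal F_n$ be the resulting filtration, and put
\[
F_n=\E(F\mid\mathcal F_n),\qquad V_n=\Var(F\mid\mathcal F_n).
\]
Let $t_n$ be the rescaled distance of the current column from the axis. Call a history \emph{good} if it extends to a height function within $\delta_NN$ of the limit shape, with $\delta_N$ from Lemma~\ref{l:conc}. All histories are good outside an event of probability $O(e^{-N})$. There are $O(N^2)$ steps, and $V_n$ and $|F_{n+1}-F_n|$ are always bounded. So the other histories are negligible.

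\emph{Conditional variances.} Take any steps $n=n(N)$ with $t_n\to t$, and any good histories. The unrevealed vertices converge to $\Omega^t$, apart from possible components with $o(N^2)$ vertices in total. Such components are independent of the rest, and negligible by Proposition~\ref{p:bound}. So $V_n\to s(t)$ by Proposition~\ref{p:var}. Since this holds for every sequence, $s$ is continuous. Moreover $\rho_n=V_n-s(t_n)$ tends to zero uniformly over steps and good histories.

\emph{Jumps.} The vertex revealed at a given step has a fixed neighbour, so it can take at most two values. If there are two, the corresponding conditional laws are ordered, and their mean heights differ by a function $U$ with $0\le U\le1$. Along a sequence as above, they form a monotone pair on $\Omega^t$ with $\lambda_N=1$. Its source is the limit of the revealed vertices and its mirror image, which lie outside $\Omega^t$.

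The response is harmonic on $\Omega^t$ by Proposition~\ref{p:neumann}. The sines are bounded below on $\overline{\Omega^*}$, so the response is zero by Proposition~\ref{p:dirichlet}. Hence $|F_{n+1}-F_n|\le\langle U,|f|\rangle$ tends to zero, again uniformly.

\emph{Quadratic variation.} Let $\nu$ be the last step, and put
\[
B_n=\sum_{l<n}\Var(F_{l+1}\mid\mathcal F_l)+s(t_n)-s(t_0).
\]
Then $B_{n+1}$ is $\mathcal F_n$-measurable, and $\E(B_\nu-B_n\mid\mathcal F_n)=\rho_n-\rho_\nu$. Expanding the square gives
\[
\E B_\nu^2=\E\sum_{n<\nu}(B_{n+1}-B_n)(\rho_n+\rho_{n+1}-2\rho_\nu).
\]
This tends to zero, because $\E\sum|B_{n+1}-B_n|\le\Var F+s(t_0)$ is bounded. So the conditional variances of the increments add up to $\iint G^+_{\Omega^*}ff+o(1)$ in probability. By the martingale central limit theorem \cite[Corollary 3.1]{HH}, $F-F_0$ converges to a centered Gaussian with this variance.

Finally,
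\[
\Var F_0=\Var F-\E V_0\longrightarrow\iint(G_L^+-G^+_{\Omega^*})ff.
\]
The right side tends to zero as $\Omega^*$ increases to $L$.
\end{proof}

We end by comparing with the doubled domain.

\begin{corollary}\label{c:double}
Let $\Phi$ be the Dirichlet GFF on $L$. When tested against functions in $L^2(L)$, the centered height function of a uniform tiling of $\widehat R_N$ converges to $\Phi$. That of a uniform symmetric tiling converges to $(\Phi(x)+\Phi(\bar x))/\sqrt2$.
\end{corollary}

\begin{proof}
For the first statement, translate $\widehat R_N$ to the left of the axis and apply Theorem~\ref{t:main} with no free side. For the second, $G_L(\bar x,\bar y)=G_L(x,y)$, so the stated field has covariance $G_L^+$.
\end{proof}

In particular, imposing the symmetry doubles the limiting variance of every even linear statistic. For the half-hexagon of \cite{DR,Pa}, the region $L$ is the inside of the inscribed ellipse. Map it conformally, in the Kenyon--Okounkov structure, onto the unit disc so that the axis goes to the real diameter. The limiting covariance of the symmetric boxed plane partition at the points with images $a,b$ is then
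\[
-\frac1{2\pi^2}\log\left|\frac{(a-b)(a-\bar b)}{(1-a\bar b)(1-ab)}\right|,
\]
where the bar now denotes complex conjugation.

\end{document}
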